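\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dive}{div}

\numberwithin{equation}{section}

\begin{document}

\title{Control of the conformal spectrum by its first eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $M$ be a compact Riemannian manifold of dimension $n\ge2$, and let
  $\Lambda_k$ be the supremum of the $k$-th normalized eigenvalue of the
  Laplacian over its conformal class. We prove that
  $\Lambda_k\le C\,n\,k^{2/n}\Lambda_1$, where $C$ is an absolute constant.
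  The orders in $k$ and in $n$ are optimal. It follows that the Li--Yau
  inequality extends to the whole spectrum:
  $\lambda_k|M|^{2/n}\le Cn^2V_c(M)^{2/n}k^{2/n}$, where $V_c(M)$ is the
  conformal volume. The bound of this type known so far depends on the
  dimension of an ambient sphere. We obtain similar estimates for Steklov
  eigenvalues and for submanifolds of arbitrary codimension. We also show that
  the Li--Yau inequality cannot be reversed: on a closed $4$-manifold there are
  conformal classes with bounded $\Lambda_1$ and arbitrarily large conformal
  volume.
\end{abstract}

\maketitle

\section{Introduction}
This paper shows that, in a conformal class, any upper bound for the first
eigenvalue of the Laplacian yields an upper bound of Weyl order for all the
others. Let $(M,g)$ be a compact connected Riemannian manifold of dimension
$n\ge2$ and volume $|M|_g$. Its boundary is smooth and may be empty. We write
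$$0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots\nearrow\infty$$
for the eigenvalues of the Laplacian, with Neumann conditions on $\partial M$.
The \emph{conformal spectrum}, introduced by Colbois and El
Soufi~\cite{ce03}, is the sequence
$$\Lambda_k(M,[g])=\sup_{\tilde g\in[g]}
  \lambda_k(\tilde g)\,|M|_{\tilde g}^{2/n},\qquad k\ge1.$$

\subsection{Stiffness and mass}
The eigenvalues of $\tilde g=\rho^2g$ describe the vibrations of a body with
stiffness $\rho^{n-2}$ and mass density $\rho^n$. In their work on the Steklov
problem, Colbois, El Soufi and Girouard~\cite{ceg} treat these two quantities
separately. They localize test functions according to the mass, which may be
any non-atomic measure. The stiffness enters only through H\"older's
inequality, so that dividing the mass into $k$ parts costs a factor $k^{2/n}$.
This idea is the basis of the present paper.

\subsection{Upper bounds in a conformal class}
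Let $\phi:M\to\Sp^m$ be a conformal immersion into the unit sphere, and let
$V_c(m,\phi)$ be the supremum of the volumes of the immersions
$\gamma\circ\phi$, where $\gamma$ ranges over the conformal diffeomorphisms of
$\Sp^m$. Following Li and Yau~\cite{liyau}, set
$$V_c(m,M)=\inf_\phi V_c(m,\phi),\qquad V_c(M)=\lim_{m\to\infty}V_c(m,M).$$
The sequence $V_c(m,M)$ is non-increasing, and it is finite for large $m$. Its
limit is the \emph{conformal volume}. Extending a theorem of
Hersch~\cite{hersch}, Li and Yau for surfaces and El Soufi and
Ilias~\cite{ei86} in all dimensions proved that
\begin{equation}\label{ineqLY}
  \Lambda_1(M,[g])\le n\,V_c(M)^{2/n}.
\end{equation}

For higher eigenvalues, Korevaar~\cite{kvr} proved that
$\Lambda_k\le C([g])k^{2/n}$. Grigor'yan, Netrusov and Yau~\cite{gyn} turned his
method into a decomposition theorem for metric spaces in which each ball can be
covered by a bounded number of balls of half the radius. Hassannezhad~\cite{has}
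used it to obtain bounds in terms of the volume of a conformal metric with a
lower Ricci bound. The result closest to ours is that of
Kokarev~\cite{kokarev}:
\begin{equation}\label{ineqKok}
  \Lambda_k(M,[g])\le C(n,m)\,V_c(m,M)^{2/n}k^{2/n}.
\end{equation}
See also~\cite{cpv} for manifolds with boundary, and~\cite{weyl} for the limit
$k\to\infty$ in a fixed class. The constant in~\eqref{ineqKok} involves the
covering number of $\Sp^m$, which grows exponentially with $m$. Hence one
cannot let $m$ tend to infinity, and the following problem has, to our
knowledge, remained open.

\medskip
\begin{question}\label{quest}
  Is $\Lambda_k(M,[g])$ bounded by $C(n)V_c(M)^{2/n}k^{2/n}$, with a constant
  that depends only on the dimension of $M$?
\end{question}

\medskip
We answer it by proving a stronger statement, which involves no ambient space.
Throughout the introduction $C$ is an absolute constant. One may take $C=10^8$.

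\subsubsection*{The first conformal eigenvalue}
\begin{thm}\label{thmFirst}
  For every compact connected Riemannian manifold $(M,g)$ of dimension $n\ge2$
  and every $k\ge1$,
  \begin{equation}\label{ineqFirst}
    \Lambda_k(M,[g])\le C\,n\,k^{2/n}\,\Lambda_1(M,[g]).
  \end{equation}
\end{thm}

Thus the best constant in Korevaar's inequality lies between $\Lambda_1$ and
$Cn\Lambda_1$, in every conformal class.

\subsubsection*{Conformal volume}
\begin{thm}\label{thmVc}
  For every compact connected Riemannian manifold $(M,g)$ of dimension $n\ge2$
  and every $k\ge1$,
  \begin{equation}\label{ineqVc}
    \lambda_k(g)\,|M|_g^{2/n}\le C\,n^2\,V_c(M)^{2/n}k^{2/n}.
  \end{equation}
\end{thm}

\begin{rem}\label{remSharp}
  Both inequalities are optimal in $k$ and in $n$, up to the value of $C$.
  Indeed, by Weyl's law $\lambda_k|M|^{2/n}\sim W_nk^{2/n}$, where
  $W_n=4\pi^2\omega_n^{-2/n}$ and $\omega_n$ is the volume of the unit ball of
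  $\R^n$. The round sphere has $V_c=|\Sp^n|$ and $\Lambda_1=n|\Sp^n|^{2/n}$.
  Since $\omega_n|\Sp^n|=2(2\pi)^n/n!$ and $n!\ge(n/e)^n$,
  \begin{equation}\label{ineqWeyl}
    n^2|\Sp^n|^{2/n}\le 2e^2\,W_n.
  \end{equation}
\end{rem}

\subsubsection*{Large conformal volume}
Theorems~\ref{thmFirst} and~\ref{thmVc} would be equivalent, up to constants
depending on $n$, if~\eqref{ineqLY} could be reversed. It cannot.

\begin{thm}\label{thmExample}
  There are a closed $4$-manifold $M$ and metrics $g_\eps$ on $M$,
  $0<\eps\le1/e$, such that
  $$\sup_\eps\Lambda_1(M,[g_\eps])<\infty
  \quad\mbox{and}\quad
  V_c(M,[g_\eps])\ge c\,\bigl(\log(1/\eps)\bigr)^{1/5},$$
  where $c>0$ does not depend on $\eps$.
\end{thm}

\subsection{Steklov eigenvalues and submanifolds}
Suppose that $\Sigma=\partial M$ is not empty. Let
$0=\sigma_0<\sigma_1\le\cdots$ be the Steklov eigenvalues of $M$, and let
$I(M)=|\Sigma|/|M|^{(n-1)/n}$ be its isoperimetric ratio.

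\begin{thm}\label{thmSteklov}
  For every $k\ge1$,
  $$\sigma_k\,|\Sigma|^{1/(n-1)}\le
  C\,n\,\frac{\Lambda_1(M,[g])}{I(M)^{(n-2)/(n-1)}}\,k^{2/n}.$$
\end{thm}

This has the form of the estimate in~\cite{ceg}, but it needs no hypothesis on
an ambient manifold. The next result extends Reilly's inequality~\cite{reilly}
to all eigenvalues. It was obtained in~\cite{kokarev} with a constant depending
on the codimension.

\begin{thm}\label{thmReilly}
  Let $(M,g)$ be closed and isometrically immersed in $\R^m$, and let $H$ be its
  mean curvature vector, normalized so that $|H|=1$ on the unit sphere. Then,
  for every $k\ge1$,
  $$\lambda_k(g)\,|M|_g\le C\,n\,k\int_M|H|^2\,dv_g.$$
  If $n=2$, the left-hand side may be computed for any metric conformal to $g$.
\end{thm}

\subsection{Sources of the method}
All the upper bounds above come from Theorem~\ref{main}, which concerns
independent stiffness and mass. We keep the scheme of~\cite{ceg}, but we replace
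the annuli of~\cite{gyn} by a partition of unity obtained from repeated
bisection. Each bisection is produced by first eigenfunctions, so no covering
property is needed.

Several ingredients are classical. Repeated bisection goes back to Lipton and
Tarjan~\cite{lt}. It was used for spectral clustering in~\cite{kvv} and for
widths of conformal metrics in~\cite{gal}. The truncation in
Lemma~\ref{lemBisect} is Maz'ya's~\cite{mazya}, and we conclude by an averaging
argument of the kind used by Kr\"oger~\cite{kroger}. Eigenvalues with two weights
were studied in~\cite{ce19}, and their relation to extremal conformal metrics
in~\cite{km,vinokurov}. Section~\ref{secRelation} proves the comparison that we
need directly, using the first variation argument of
Nadirashvili~\cite{nad} and El Soufi and Ilias~\cite{ei08}.
Theorem~\ref{thmExample} relies on the Hilbert space case of the vertical versus
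horizontal inequality on the Heisenberg group~\cite{ant,ln}.

\section{The main theorem and its proof}\label{secMain}
Integrals are taken over $M$ with respect to $dv_g$, unless another measure is
indicated. A pair $(a,b)$ of bounded measurable functions on $M$ is
\emph{admissible} if $\operatorname{ess\,inf}a>0$, $b\ge0$ and $\int b>0$. We
write
$$\mu=b\,dv_g,\qquad E_a(u)=\int a|du|^2,\qquad
  \Var_b(u)=\min_{c\in\R}\int(u-c)^2\,d\mu.$$
The eigenvalue problem
\begin{equation}\label{eqEigen}
  \int a\langle du,d\varphi\rangle=\lambda\int u\varphi\,d\mu
  \quad\mbox{for all }\varphi\in H^1(M)
\end{equation}
has a discrete spectrum
$0=\lambda_0<\lambda_1(a,b)\le\lambda_2(a,b)\le\cdots$, and $\lambda_1(a,b)$ is
the infimum of $E_a(u)/\Var_b(u)$. If $f_0,f_1,\dots$ are corresponding
eigenfunctions, orthonormal in $L^2(\mu)$, then every $u\in H^1(M)$ satisfies
\begin{equation}\label{ineqProj}
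  E_a(u)\ge\lambda_k(a,b)\Bigl(\int u^2\,d\mu
  -\sum_{i=0}^{k-1}\Bigl(\int uf_i\,d\mu\Bigr)^2\Bigr).
\end{equation}

Fix $p\in[2,\infty)$ and let $q=p/(p-2)\in(1,\infty]$. Define
$$\bar\lambda_k(a,b)=\lambda_k(a,b)\,\frac{\int b}{\|a\|_{q}},\qquad
  \cL_k^p=\sup_{(a,b)\text{ admissible}}\bar\lambda_k(a,b),$$
where $\|\cdot\|_q$ is the norm of $L^q(M,dv_g)$. When $p=n$, the value of
$\bar\lambda_k$ on the pair $(\rho^{n-2},\rho^n)$ is the normalized eigenvalue
of the metric $\rho^2g$. Therefore
\begin{equation}\label{ineqTrivial}
  \Lambda_k(M,[g])\le\cL_k^n.
\end{equation}

\begin{thm}\label{main}
  Let $C_0=3\cdot10^6$. For every $p\in[2,\infty)$ and every $k\ge1$,
  $$\cL_k^p\le C_0\,p\,k^{2/p}\,\cL_1^p.$$
\end{thm}

In the rest of this section we write $L=\cL_1^p$, and we may assume that
$L<\infty$. A first eigenfunction can be concentrated on a very small part of
the mass. The next lemma gets around this by using many restrictions of $\mu$.

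\begin{lemma}\label{lemBisect}
  Let $(a,b)$ be admissible. There is $u\in H^1(M)$ with $0\le u\le1$ such that
  $$\mu(u=0)\ge\frac{\mu(M)}{40},\qquad \mu(u=1)\ge\frac{\mu(M)}{40},\qquad
    E_a(u)\le\frac{15}2L\|a\|_q.$$
\end{lemma}

\begin{proof}
  Normalize $b$ so that $\mu(M)=1$, and set $K=\frac43L\|a\|_q$.

  \medskip
  Let $S$ be a measurable set with $\mu(S)\ge3/4$, and let $\mu_S$ be the
  restriction of $\mu$ to $S$. We claim that there is $\varphi\in H^1(M)$ with
  $0\le\varphi\le1$ such that
  \begin{equation}\label{ineqPiece}
    \mu_S(\varphi>0)\le\frac{\mu(S)}2,\qquad
    E_a(\varphi)+K\mu_S(\varphi>0)<10K\mu_S(\varphi=1).
  \end{equation}
  By the definition of $L$, we have $\lambda_1(a,b1_S)\le K$. Let $f$ be a first
  eigenfunction of this pair and let $c$ be a median of $f$ for $\mu_S$. Then
  $E_a(f)\le K\int(f-c)^2d\mu_S$. Hence one of the two functions $v=(f-c)_\pm$
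  satisfies
  $$\int v^2\,d\mu_S>0,\qquad E_a(v)\le K\int v^2\,d\mu_S,\qquad
    \mu_S(v>0)\le\frac{\mu(S)}2.$$
  For $t>0$, let $\varphi_t=\min\{1,(v/t-1)_+\}$. Fubini's theorem gives
  \begin{align*}
    \int_0^\infty E_a(\varphi_t)\,t\,dt&=(\log2)\,E_a(v),\\
    \int_0^\infty\mu_S(\varphi_t>0)\,t\,dt&=\frac12\int v^2\,d\mu_S,\\
    \int_0^\infty\mu_S(\varphi_t=1)\,t\,dt&=\frac18\int v^2\,d\mu_S.
  \end{align*}
  Since $\log2+\frac12<\frac{10}8$, some $\varphi_t$
  satisfies~\eqref{ineqPiece}. This proves the claim.

  \medskip
  Now let $\mathcal A$ be the set of all $u\in H^1(M)$ such that $0\le u\le1$ and
  $$\mu(u>0)\le\frac58,\qquad E_a(u)+K\mu(u>0)\le10K\mu(u=1).$$
  It contains $0$ and is bounded in $H^1(M)$. Along a sequence which converges
  weakly in $H^1(M)$ and almost everywhere, $E_a(u)$ and $\mu(u>0)$ are lower
  semicontinuous, while $\mu(u=1)$ is upper semicontinuous. Thus $\mu(u=1)$
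  attains its maximum over $\mathcal A$ at some $u$.

  Suppose that $s=\mu(u>0)$ is at most $1/4$. Take $\varphi$ as
  in~\eqref{ineqPiece} with $S=\{u=0\}$, and let $u'=\max\{u,\varphi\}$. Then
  $E_a(u')\le E_a(u)+E_a(\varphi)$, and
  \begin{align*}
    \mu(u'>0)&=s+\mu_S(\varphi>0)\le s+\frac{1-s}2\le\frac58,\\
    \mu(u'=1)&\ge\mu(u=1)+\mu_S(\varphi=1)>\mu(u=1).
  \end{align*}
  So $u'$ belongs to $\mathcal A$, which contradicts the maximality of $u$.

  Hence $s>1/4$. The inequalities defining $\mathcal A$ now give
  $\mu(u=1)\ge s/10>1/40$ and $\mu(u=0)\ge3/8$. Since $\mu(u=1)\le s$, they also
  give $E_a(u)\le9Ks\le\frac{15}2L\|a\|_q$.
\end{proof}

The transition region of a bisection can be made to carry a fraction $2/N$ of
the mass, at the price of a factor $N$ in the energy.

\begin{lemma}\label{lemThin}
  Let $a,b\ge0$ be bounded measurable functions, neither of which vanishes almost
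  everywhere, and let $N\ge1$ be an integer. There is $\theta\in H^1(M)$ with
  $0\le\theta\le\pi/2$ such that
  \begin{gather*}
    \mu(\theta=0)\ge\frac{\mu(M)}{40},\qquad
    \mu(\theta=\pi/2)\ge\frac{\mu(M)}{40},\\
    \mu(0<\theta<\pi/2)\le\frac{2\mu(M)}N,\qquad
    E_a(\theta)\le40NL\|a\|_q.
  \end{gather*}
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lemBisect} to $(a+\eta,b)$, with $\eta>0$ so small that the
  resulting function satisfies $E_a(u)\le8L\|a\|_q$. The sets
  $A_i=\{i-1<Nu<i\}$, $1\le i\le N$, are disjoint. So one of them satisfies
  $$\frac{\mu(A_i)}{\mu(M)}+\frac1{8L\|a\|_q}\int_{A_i}a|du|^2\le\frac2N.$$
  The function $\theta=\frac\pi2\min\{1,(Nu-i+1)_+\}$ has the required
  properties, because $E_a(\theta)\le4\pi^2NL\|a\|_q$.
\end{proof}

We now iterate. The early cuts are few, so we can afford to make them thin. The
late cuts are numerous, and we allow them to be thick.

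\begin{prop}\label{propPartition}
  Let $(a,b)$ be admissible with $\mu(M)=1$, and let $0<\tau<1$. There is a
  finite family $\cF$ of non-negative functions in $H^1(M)$ such that
  $$\sum_{\chi\in\cF}\chi^2=1,\qquad
    \mu(\chi>0)\le\tau\ \mbox{ for every }\chi\in\cF,$$
  and
  $$\sum_{\chi\in\cF}E_a(\chi)\le\frac{C_0}4\,p\,\tau^{-2/p}L\|a\|_q.$$
\end{prop}

\begin{proof}
  Let $\kappa=39/40$ and $r=\kappa^{1/p}$. By Bernoulli's inequality,
  $1-r\ge1/(40p)$. Let $J$ be the least integer with $\kappa^J\le\tau$. For
  $0\le j<J$, set $N_j=\lceil160\,r^{j+1-J}\rceil$. Then
  \begin{equation}\label{ineqNj}
    N_j\le161\,r^{j+1-J},\qquad
    \sum_{j=0}^{J-1}\frac2{N_j}\le\frac1{80(1-r)}\le\frac p2.
  \end{equation}

  We construct families $\cF_0,\dots,\cF_J$, with repetitions allowed, such that
  the squares of the members of $\cF_j$ add up to $1$ and
  $\mu(\chi>0)\le\kappa^j$ for every $\chi\in\cF_j$. Start with $\cF_0=\{1\}$.
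  Given $\cF_j$, let $\cF_j'$ consist of its members with
  $\mu(\chi>0)>\kappa^{j+1}$. For each $\chi\in\cF_j'$, apply
  Lemma~\ref{lemThin} with $N=N_j$ to the pair
  $$\bigl(a\chi^2,\ b1_{\{\chi>0\}}\bigr),$$
  and replace $\chi$ by the two functions $\chi\cos\theta$ and $\chi\sin\theta$.
  Keep the other members of $\cF_j$. Each new function is positive on a set of
  $\mu$-measure at most $\kappa\mu(\chi>0)\le\kappa^{j+1}$. This defines
  $\cF_{j+1}$.

  \medskip
  We first count the functions which are split. Let
  $T_j=\sum_{\chi\in\cF_j}\mu(\chi>0)$. The two functions replacing $\chi$ are
  both positive only where $\chi>0$ and $0<\theta<\pi/2$. Thus
  $T_{j+1}\le(1+2/N_j)T_j$, and~\eqref{ineqNj} gives $T_j\le e^{p/2}$. The number
  $\nu_j$ of members of $\cF_j'$ is at most $T_j\kappa^{-j-1}$, so that
  $$\nu_j^{2/p}\le e\,r^{-2(j+1)}.$$
  Since $\sum\chi^2=1$, H\"older's inequality gives
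  \begin{equation}\label{ineqHolder}
    \sum_{\chi\in\cF_j'}\|a\chi^2\|_q
    \le\nu_j^{2/p}\Bigl(\int a^q\sum_{\chi\in\cF_j'}\chi^{2q}\Bigr)^{1/q}
    \le\nu_j^{2/p}\|a\|_q.
  \end{equation}
  When $p=2$, the resulting inequality holds simply because
  $\|a\chi^2\|_\infty\le\|a\|_\infty$.

  \medskip
  Next we estimate the energy. We have
  $$|d(\chi\cos\theta)|^2+|d(\chi\sin\theta)|^2=|d\chi|^2+\chi^2|d\theta|^2.$$
  So splitting $\chi$ increases the total energy by $E_{a\chi^2}(\theta)$, which
  is at most $40N_jL\|a\chi^2\|_q$. By~\eqref{ineqNj} and~\eqref{ineqHolder},
  passing from $\cF_j$ to $\cF_{j+1}$ increases it by at most
  $$40N_j\nu_j^{2/p}L\|a\|_q\le6440\,e\,r^{-2J}\,r^{J-1-j}L\|a\|_q.$$
  Finally $\sum_jr^{J-1-j}\le40p$ and
  $r^{-2J}\le(\kappa\tau)^{-2/p}\le\frac{40}{39}\tau^{-2/p}$. Since
  $6440\,e\cdot40\cdot\frac{40}{39}<C_0/4$, we can take $\cF=\cF_J$.
\end{proof}

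\begin{proof}[Proof of Theorem~\ref{main}]
  Let $(a,b)$ be admissible with $\mu(M)=1$, and apply
  Proposition~\ref{propPartition} with $\tau=1/(2k)$. For each $i$, the
  Cauchy--Schwarz inequality gives
  $$\sum_{\chi\in\cF}\Bigl(\int\chi f_i\,d\mu\Bigr)^2
    \le\sum_{\chi\in\cF}\mu(\chi>0)\int\chi^2f_i^2\,d\mu\le\frac1{2k}.$$
  We add the inequalities~\eqref{ineqProj} for all $u=\chi\in\cF$ and obtain
  $$\frac12\lambda_k(a,b)\le\sum_{\chi\in\cF}E_a(\chi)
    \le\frac{C_0}4\,p\,(2k)^{2/p}L\|a\|_q.$$
  The theorem follows, since $2^{2/p}\le2$.
\end{proof}

\section{Applications of Theorem~\ref{main}}\label{secApplications}
It remains to estimate $\cL_1^p$. We use Hersch's lemma~\cite{hersch,liyau}: if
$\nu$ is a finite non-atomic measure on $\Sp^m\subset\R^{m+1}$, then
$\int\gamma\,d\nu=0$ for some conformal diffeomorphism $\gamma$ of $\Sp^m$.

Let $\phi:M\to\Sp^m$ be an immersion and let $(a,b)$ be admissible. The measure
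$\phi_*\mu$ has no atoms, so we can choose $\gamma$ such that the components of
$\gamma\circ\phi$ have mean zero for $\mu$. Their squares add up to $1$. Using
them as test functions, and then H\"older's inequality, we get
$$\lambda_1(a,b)\int b\le\int a\,|d(\gamma\circ\phi)|^2
  \le\|a\|_q\Bigl(\int|d(\gamma\circ\phi)|^p\Bigr)^{2/p}.$$
Therefore
\begin{equation}\label{ineqHersch}
  \cL_1^p\le\sup_\gamma\Bigl(\int|d(\gamma\circ\phi)|^p\Bigr)^{2/p}.
\end{equation}
The dimension $m$ does not appear in this bound.

\subsection{Conformal volume}
\begin{proof}[Proof of Theorem~\ref{thmVc}]
  If $\phi$ is conformal, then $\int|d(\gamma\circ\phi)|^n$ is $n^{n/2}$ times the
  volume of the immersion $\gamma\circ\phi$. Take $p=n$ in~\eqref{ineqHersch},
  and then the infimum over $\phi$ and $m$. This gives
  \begin{equation}\label{ineqL1Vc}
    \cL_1^n\le n\,V_c(M)^{2/n}<\infty.
  \end{equation}
  We conclude by~\eqref{ineqTrivial} and Theorem~\ref{main}.
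\end{proof}

This answers Question~\ref{quest}. Together with~\eqref{ineqWeyl}, it shows that
on conformally round manifolds Weyl's law is an upper bound up to a factor
independent of the dimension.

\begin{cor}
  If $(M,g)$ embeds conformally in $\Sp^n$, then for every $k\ge1$,
  $$\lambda_k(g)\,|M|_g^{2/n}\le2e^2C_0\,W_n\,k^{2/n}.$$
\end{cor}

\subsection{Submanifolds of Euclidean space}
\begin{proof}[Proof of Theorem~\ref{thmReilly}]
  Let $x:M\to\R^m$ be the immersion, and let $\Pi:\R^m\to\Sp^m$ be the inverse of
  the stereographic projection. We apply~\eqref{ineqHersch} with $p=2$ and
  $\phi=\Pi\circ x$. Up to an isometry of $\Sp^m$, each map $\gamma\circ\phi$ is
  of the form $\Pi((x-y)/t)$, with $y\in\R^m$ and $t>0$. After a translation we
  may assume that $y=0$, and then
  $$|d(\gamma\circ\phi)|^2=\frac{4nt^2}{(t^2+|x|^2)^2}.$$
  The integral of this function is at most $n\int|H|^2$. This estimate is due to
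  El Soufi and Ilias~\cite{ei92}, and we recall a proof. Let
  $Y=x/(t^2+|x|^2)$, and let $x^\perp$ be the normal part of $x$. Since $n\ge2$,
  $$\dive_MY\ge n\,\frac{t^2+|x^\perp|^2}{(t^2+|x|^2)^2},\qquad
    |\langle H,Y\rangle|\le\frac{|H|^2}4+\frac{|x^\perp|^2}{(t^2+|x|^2)^2}.$$
  The estimate follows from the identity
  $\int\dive_MY=-n\int\langle H,Y\rangle$.

  Thus $\cL_1^2\le n\int|H|^2$, and Theorem~\ref{main} gives
  $$\lambda_k(1,b)\int b\le2C_0\,n\,k\int|H|^2$$
  for every admissible pair $(1,b)$. Take $b=1$, or take $b=\rho^2$ when $n=2$.
\end{proof}

\subsection{The Steklov problem}
\begin{prop}\label{propSteklov}
  If $\Sigma=\partial M$ is not empty, then for every $k\ge1$,
  $$\sigma_k\,|\Sigma|\le C_0\,n\,k^{2/n}\,\cL_1^n\,|M|^{(n-2)/n}.$$
\end{prop}

\begin{proof}
  Let $b_t$ be $1/t$ times the indicator function of the $t$-neighborhood of
  $\Sigma$. Integration along normal geodesics and the trace inequality give
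  $$\Bigl|\int u^2b_t-\int_\Sigma u^2\,dv_\Sigma\Bigr|
    \le C(M,g)\sqrt t\,\|u\|_{H^1}^2$$
  for small $t$. Hence $\int b_t\to|\Sigma|$ and, by the min-max principle,
  $\lambda_k(1,b_t)\to\sigma_k$ as $t\to0$. Apply Theorem~\ref{main} with $p=n$
  to the pairs $(1,b_t)$.
\end{proof}

\section{Relation between weighted eigenvalues and conformal
eigenvalues}\label{secRelation}
In this section $p=n$. To prove Theorems~\ref{thmFirst} and~\ref{thmSteklov}, we
must show that little is gained by choosing the stiffness and the mass
independently.

\begin{prop}\label{propCompare}
  We have $\cL_1^n\le24\,\Lambda_1(M,[g])$.
\end{prop}

We will use the following uniform Poincar\'e inequality. For $A,m_*>0$ there is
$C_*=C_*(M,g,A,m_*)$ such that
\begin{equation}\label{ineqPoincare}
  \int v^2\le C_*\int|dv|^2
  \quad\mbox{whenever}\quad
  0\le b\le A,\ \ \int b\ge m_*,\ \ \int vb=0.
\end{equation}
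To see this, write $v=v_0+c$ with $\int v_0=0$. Then
$|c|\le\|b\|_2\|v_0\|_2/m_*$, and the usual Poincar\'e inequality applies to
$v_0$.

\begin{lemma}\label{lemSmooth}
  Let $(a,b)$ be admissible. Suppose that $n=2$, or that $n\ge3$ and $b=a^q$.
  Then $\bar\lambda_1(a,b)\le\Lambda_1(M,[g])$.
\end{lemma}

\begin{proof}
  If $n=2$, then $\bar\lambda_1(a,b)\le\bar\lambda_1(1,b)$, so we may assume that
  $a=1$. In both cases there are smooth positive functions $\rho_j$ such that the
  pairs $(a_j,b_j)=(\rho_j^{n-2},\rho_j^n)$ are uniformly bounded and converge
  almost everywhere to $(a,b)$, with $a_j$ bounded away from zero. The
  normalizing factors $\int b_j/\|a_j\|_q$ converge, and
  $\bar\lambda_1(a_j,b_j)\le\Lambda_1$.

  Let $u_j$ be a first eigenfunction of $(a_j,b_j)$ with $\int u_j^2b_j=1$.
  By~\eqref{ineqPoincare}, a subsequence converges to some $u$, weakly in $H^1$
  and strongly in $L^2$. Then $\Var_b(u)=1$, and $\sqrt{a_j}\,du_j$ converges
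  weakly in $L^2$ to $\sqrt a\,du$. Along this subsequence,
  $\lambda_1(a,b)\le E_a(u)\le\liminf\lambda_1(a_j,b_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propCompare}]
  By Lemma~\ref{lemSmooth} we may assume that $n\ge3$, so that $1<q<\infty$. Let
  $(a_0,b_0)$ be admissible and let $0<\eps<\operatorname{ess\,inf}a_0$. We will
  remove the useless parts of $a_0$ and $b_0$, and show that what remains of the
  stiffness defines a metric with a large first eigenvalue.

  \medskip
  \emph{A maximizing pair.} Consider the functional
  $$F(a,b)=\lambda_1(a,b)\Bigl(\int b\Bigr)^2\|a\|_q^{-1/2}
    =\bar\lambda_1(a,b)\,\|a\|_q^{1/2}\int b$$
  on the admissible pairs with $\eps\le a\le a_0$ and $b\le b_0$.
  By~\eqref{ineqL1Vc}, $\bar\lambda_1$ is bounded. So the condition
  $F(a,b)\ge F(a_0,b_0)$ implies
  \begin{equation}\label{ineqLower}
    \bar\lambda_1(a,b)\ge\bar\lambda_1(a_0,b_0),\qquad
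    \int b\ge m_*,\qquad\|a\|_q\ge a_*,
  \end{equation}
  where $m_*,a_*>0$ do not depend on $\eps$. For fixed $u\in H^1(M)$, both
  $E_a(u)$ and $\Var_b(u)$ are continuous for the weak-$*$ topology on such
  pairs. Hence $\lambda_1$ is upper semicontinuous. Since $\|a\|_q$ is lower
  semicontinuous, $F$ attains its maximum at some pair $(a,b)$. Write
  $\lambda=\lambda_1(a,b)$ and $m=\int b$.

  \medskip
  \emph{The first variation.} Let $s,\sigma:M\to[0,1]$ be measurable. For small
  $t>0$, the pair
  $$a_t=a-ts(a-\eps),\qquad b_t=(1-t\sigma)b$$
  is a competitor. Let $u_t$ be a first eigenfunction of $(a_t,b_t)$, translated
  and scaled so that $\int u_tb=0$ and $\int u_t^2b=1$. Then $E_a(u_t)\ge\lambda$,
  and so
  $$\lambda_1(a_t,b_t)=\frac{E_{a_t}(u_t)}{\Var_{b_t}(u_t)}
    \ge\frac{\lambda-t\int s(a-\eps)|du_t|^2}{1-t\int\sigma u_t^2b}.$$
  Since $(1-t)a\le a_t\le a$ and $(1-t)b\le b_t\le b$, we also have
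  $E_a(u_t)\le\lambda/(1-t)^2$. Thus, along a sequence $t\to0$, the functions
  $u_t$ converge strongly in $H^1$ to a first eigenfunction $u$ of $(a,b)$ with
  $\int u^2b=1$. Expanding $\log F(a_t,b_t)\le\log F(a,b)$ to first order gives
  \begin{equation}\label{ineqVariation}
    \int s(a-\eps)\Bigl(\frac{a^{q-1}}{2\int a^q}-\frac{|du|^2}\lambda\Bigr)
    +\int\sigma b\Bigl(u^2-\frac2m\Bigr)\le0.
  \end{equation}

  Here $u$ depends on $(s,\sigma)$. However, the pairs $(|du|^2,u^2)$, for $u$ a
  normalized first eigenfunction, have a compact convex hull in a
  finite-dimensional space. The left-hand side of~\eqref{ineqVariation} is
  affine in this pair and linear in $(s,\sigma)$. By the minimax theorem, one
  element of the convex hull satisfies~\eqref{ineqVariation} for all
  $(s,\sigma)$. It is of the form $(|d\Phi|^2,|\Phi|^2)$, where
  $\Phi:M\to\R^N$ has components in the first eigenspace of $(a,b)$. With
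  $R^2=2/m$, we conclude that, almost everywhere,
  \begin{equation}\label{ineqPhi}
    |\Phi|\le R\ \mbox{ on }\{b>0\},\qquad
    a^{q-1}\le\frac{2\int a^q}\lambda\,|d\Phi|^2\ \mbox{ on }\{a>\eps\}.
  \end{equation}

  In fact $|\Phi|\le R$ almost everywhere on $M$. Indeed, let $\xi\in\R^N$ be a
  unit vector, let $u=\langle\xi,\Phi\rangle$, and take $\varphi=(u-R)_+$
  in~\eqref{eqEigen}. The right-hand side is zero, so $\varphi$ is constant. It
  vanishes on $\{b>0\}$, so it is zero.

  \medskip
  \emph{The first eigenvalue of $(a,a^q)$.} Let $v$ be smooth with $\int vb=0$,
  and put $X=\int av^2|d\Phi|^2$. We test the equation of each component $\Phi_i$
  against $v^2\Phi_i$ and add the results:
  \begin{align*}
    X&=\lambda\int v^2|\Phi|^2b
       -2\sum_i\int av\Phi_i\langle dv,d\Phi_i\rangle\\
     &\le R^2E_a(v)+\frac12X+2R^2E_a(v).
  \end{align*}
  Thus $X\le12E_a(v)/m$. We use this and~\eqref{ineqPhi} on $\{a>\eps\}$. On
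  $\{a=\eps\}$ we use~\eqref{ineqPoincare} and $a\ge\eps$. This gives
  $$\Var_{a^q}(v)\le\int v^2a^q
    \le\Bigl(\frac{24\int a^q}{\lambda m}+C_*\eps^{q-1}\Bigr)E_a(v),$$
  where $C_*$ does not depend on $\eps$. By Lemma~\ref{lemSmooth}
  and~\eqref{ineqLower},
  $$\frac1{\Lambda_1}\le\frac1{\bar\lambda_1(a,a^q)}
    \le\frac{24}{\bar\lambda_1(a,b)}+C_*\eps^{q-1}\|a\|_q^{1-q}
    \le\frac{24}{\bar\lambda_1(a_0,b_0)}+C_*\eps^{q-1}a_*^{1-q}.$$
  Letting $\eps\to0$, we obtain $\bar\lambda_1(a_0,b_0)\le24\Lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmFirst} and~\ref{thmSteklov}]
  By~\eqref{ineqTrivial}, Theorem~\ref{main} and Proposition~\ref{propCompare},
  $$\Lambda_k\le\cL_k^n\le C_0\,n\,k^{2/n}\cL_1^n
    \le24C_0\,n\,k^{2/n}\Lambda_1.$$
  Theorem~\ref{thmSteklov} follows from Propositions~\ref{propSteklov}
  and~\ref{propCompare}, because
  $|M|^{(n-2)/n}=(|\Sigma|/I(M))^{(n-2)/(n-1)}$.
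\end{proof}

\section{Construction of large conformal volumes}\label{secLarge}
We now prove Theorem~\ref{thmExample}. Let $\mathbb H$ be the Heisenberg group,
that is, $\R^3$ with the product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').$$
Let $G=\mathbb H\times\R/\Z$, with coordinate $s$ on the last factor, and let
$M$ be the quotient of $G$ by left multiplication by the integer points of
$\mathbb H$. The left-invariant vector fields
$$X=\partial_x,\qquad Y=\partial_y+x\partial_z,\qquad Z=\partial_z,\qquad
  S=\partial_s$$
descend to $M$, and $[X,Y]=Z$. Let $g_\eps$ be the metric for which
$$X,\quad Y,\quad\eps Z,\quad\eps^{-1}S$$
is an orthonormal frame. Its volume element is $dx\,dy\,dz\,ds$. This measure
has total mass $1$ and is invariant under the right action of $G$.

\begin{prop}\label{propBounded}
  The numbers $\Lambda_1(M,[g_\eps])$ are bounded independently of $\eps$.
\end{prop}

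\begin{proof}
  We follow the argument of~\cite{ceg}. The metric $h=\eps^{-2}g_\eps$ has the
  orthonormal frame $\eps X,\eps Y,\eps^2Z,S$. This frame is the image of
  $X,Y,Z,S$ by an automorphism of $G$. So $(M,h)$ has a Riemannian covering
  isometric to the fixed space $(G,g_1)$. In $\mathbb H$, the volume of a ball of
  radius $r$ is comparable to $r^3$ for $r\le1$ and to $r^4$ for $r\ge1$;
  see~\cite{vsc}. In $G$ it is therefore comparable to $r^4$ for all $r>0$. Balls
  of $(M,h)$ are images of balls of $G$ with the same radius. Hence there are
  constants $D$ and $\omega$, independent of $\eps$, such that every ball of
  radius $r$ in $(M,h)$ has volume at most $\omega r^4$ and can be covered by $D$
  balls of radius $r/2$.

  Let $\tilde g$ be conformal to $h$, with volume $1$. We apply
  \cite[Theorem~1.1]{gyn} to the distance $d$ of $h$ and the non-atomic measure
  $dv_{\tilde g}$. It provides two annuli $A_i=\{r_i\le d(x_i,\cdot)<R_i\}$, each
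  of measure at least $c(D)>0$, such that the annuli
  $\{r_i/2\le d(x_i,\cdot)<2R_i\}$ are disjoint. Let $u_i$ be equal to $1$ on
  $A_i$ and to $0$ outside the larger annulus, and affine in the distance in
  between. Then $\int|du_i|_h^4\,dv_h\le32\omega$. This integral is conformally
  invariant, so H\"older's inequality gives
  $\lambda_1(\tilde g)\le\sqrt{32\omega}/c(D)$.
\end{proof}

To bound the conformal volume from below, we show that at some scale a conformal
immersion nearly collapses the $Z$-direction. It then puts too much volume in a
small ball. From now on, norms of differentials refer to $g_\eps$.

\begin{lemma}\label{lemVertical}
  Let $0<\eps\le1$, let $\phi:M\to\R^{m+1}$ be smooth with $\int\phi=0$, and set
  $\Theta(t)=\int_M|\phi(\xi e^{tZ})-\phi(\xi)|^2\,d\xi$. Then
  $$\int|\phi|^2\le\int|d\phi|^2,\qquad
    \int_0^\infty\frac{\Theta(t)}{t^2}\,dt\le\pi\int|d\phi|^2.$$
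\end{lemma}

\begin{proof}
  The flow of $Z$ has period $1$ and commutes with $X$, $Y$ and $S$. Decompose
  $\phi=\sum_{l\in\Z}\phi_l$, where $Z\phi_l=2\pi il\phi_l$. Since $X$ and $Y$
  are skew-adjoint on $L^2(M)$,
  $$2\pi|l|\,\|\phi_l\|_2^2=|\langle[X,Y]\phi_l,\phi_l\rangle|
    \le\|X\phi_l\|_2^2+\|Y\phi_l\|_2^2.$$
  The term $\phi_0$ is a function of mean zero on the flat torus $\R^3/\Z^3$ with
  coordinates $x,y,s$. So
  $4\pi^2\|\phi_0\|_2^2\le\|X\phi_0\|_2^2+\|Y\phi_0\|_2^2+\|S\phi_0\|_2^2$.
  Summing over $l$ gives the first inequality. For the second, note that
  $\Theta(t)=\sum_l4\sin^2(\pi lt)\|\phi_l\|_2^2$ and
  $\int_0^\infty4\sin^2(\pi lt)\,t^{-2}dt=2\pi^2|l|$.
\end{proof}

\begin{prop}\label{propLarge}
  There is an absolute constant $c>0$ such that
  $V_c(M,[g_\eps])\ge c\,(\log(1/\eps))^{1/5}$ for $0<\eps\le1/e$.
\end{prop}

\begin{proof}
  Let $\phi:(M,g_\eps)\to\Sp^m$ be a conformal immersion. Put $V=V_c(m,\phi)$ and
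  $\ell=\log(1/\eps)\ge1$. By Hersch's lemma we may assume that $\int\phi=0$. The
  volume of $\phi$ is $\frac1{16}\int|d\phi|^4$, so Lemma~\ref{lemVertical} gives
  $$1\le\int|d\phi|^2\le\Bigl(\int|d\phi|^4\Bigr)^{1/2}\le4\sqrt V.$$
  Let $P=\{|d\phi|^2\ge1/2\}$. Then
  $\frac12\le\int_P|d\phi|^2\le4\sqrt{V|P|}$, that is,
  \begin{equation}\label{ineqP}
    |P|\ge\frac1{64V}.
  \end{equation}
  Moreover, for every $w\in\Sp^m$ and every $\rho>0$,
  \begin{equation}\label{ineqGrowth}
    \int_{\{|\phi-w|\le\rho\}}|d\phi|^4\le256\,V\rho^4.
  \end{equation}
  This is clear if $\rho\ge1$. If $\rho<1$, compose $\phi$ with the dilation of
  ratio $1/\rho$ in stereographic coordinates centered at $w$. On the ball of
  chordal radius $\rho$ about $w$, this dilation stretches lengths by at least
  $1/(2\rho)$, and the composed immersion has volume at most $V$.

  \medskip
  We next choose a scale. Let $\bar\Theta(T)=\frac1T\int_0^T\Theta(t)\,dt$. By
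  Fubini's theorem and Lemma~\ref{lemVertical},
  $$\int_\eps^1\frac{\bar\Theta(T)}T\,\frac{dT}T
    \le\frac12\int_0^\infty\frac{\Theta(t)}{t^2}\,dt\le2\pi\sqrt V.$$
  So there is $T\in[\eps,1]$ such that
  $$\bar\Theta(T)\le2\pi\sqrt V\,r^2,\qquad\mbox{where } r^2=T/\ell.$$
  Since $1\le\ell\le1/\eps$, we have $\eps\le r\le1$.

  \medskip
  Let $B\subset G$ be the set of all
  $\eta=e^{\alpha X}e^{\beta Y}e^{tZ}e^{sS}$ with
  $$(\alpha,\beta,t,s)\in[0,r)^2\times[0,T)\times[0,1).$$
  In coordinates, $\eta=(\alpha,\beta,\alpha\beta+t,s)$, so $B$ has volume
  $r^2T=\ell r^4$. For each $\xi\in M$, the map $\eta\mapsto\xi\eta$ is injective
  on $B$ and preserves volume.

  Choose $\xi\in M$ and $\eta\in B$ independently and uniformly at random. By the
  triangle inequality and the invariance of the measure under right translations,
  the expectation of $|\phi(\xi\eta)-\phi(\xi)|^2$ is at most
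  $$4\bigl(r^2\|X\phi\|_2^2+r^2\|Y\phi\|_2^2+\|S\phi\|_2^2+\bar\Theta(T)\bigr).$$
  As $\eps\le r$, this is at most
  $4\bigl(r^2\int|d\phi|^2+\bar\Theta(T)\bigr)\le42\sqrt V\,r^2$. Set
  $$\rho^2=128\cdot42\,V^{3/2}r^2.$$
  By Markov's inequality, $|\phi(\xi\eta)-\phi(\xi)|>\rho$ with probability at
  most $1/(128V)$. By~\eqref{ineqP}, $\xi\eta\in P$ with probability at least
  $1/(64V)$. Hence there is $\xi\in M$ such that
  $$\bigl|P\cap\{|\phi-\phi(\xi)|\le\rho\}\bigr|\ge\frac{\ell r^4}{128V}.$$
  On this set $|d\phi|^4\ge1/4$, and~\eqref{ineqGrowth} yields
  $$\frac{\ell r^4}{512V}\le256\,V\rho^4=256\,(128\cdot42)^2\,V^4r^4.$$
  Thus $V\ge c\,\ell^{1/5}$, with $c$ independent of $\phi$ and $m$.
\end{proof}

Propositions~\ref{propBounded} and~\ref{propLarge} prove
Theorem~\ref{thmExample}. On these conformal classes Theorem~\ref{thmFirst}
bounds $\Lambda_k/k^{1/2}$ uniformly in $k$ and $\eps$, while the right-hand
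side of~\eqref{ineqVc} tends to infinity as $\eps\to0$.

\end{document}
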